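\documentclass[11pt]{amsart}
\usepackage{amsfonts,a4wide,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{prob}{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Zcal}{\mathcal{Z}}
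\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\Fr}{\operatorname{Fr}}

\title[Open image for pairs over complex curves]{The open image theorem for pairs of elliptic curves and quaternionic surfaces over complex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a complex curve of genus $g$, and let $E_1,E_2$ be elliptic curves over $\C(B)$ which are neither isotrivial nor geometrically isogenous. We prove that the Galois group of their torsion points has index $O((g+1)\log^2(g+2))$ in $\SL_2(\Zh)^2$, which is optimal up to the logarithm. Either curve may be replaced by an abelian surface with quaternionic multiplication, and the bound is then also optimal in the discriminants. Furthermore, we show that the genus can be replaced by the gonality when the two $j$-invariants generate $\C(B)$ and $g$ exceeds the mean of their degrees. For these pairs this gives the exponent $1/3$ in the gonality form of the geometric Frey--Mazur conjecture.
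\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a smooth projective connected curve over $\C$, with genus $g$, gonality $\gon(B)$ and function field $F$. The torsion points of an elliptic curve $E/F$ give a representation $\Gal(\overline F/F)\to\SL_2(\Zh)$. If $E$ is not isotrivial, then $B$ covers the modular curve attached to the image. By the gonality bounds of Zograf \cite{Zog} and Abramovich \cite{Abr}, the image has index $O(\gon(B))$, hence $O(g+1)$, and this is the true order of growth.

For two non-isogenous curves $E_1,E_2$, the torsion fields can be entangled even when each image is as large as possible. Over a number field, Serre \cite{Ser72} proved that the joint image of two such curves without CM is open in the group allowed by the determinants. A uniform version of his theorem would bound the primes $p$ with $E_1[p]\cong E_2[p]$, as predicted by the Frey--Mazur conjecture.

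Over $F$, this conjecture concerns curves on the diagonal quotient surfaces studied by Kani and Schanz \cite{KS}. It was proved by Bakker and Tsimerman \cite{BT16}, who bound $p$ in terms of $\gon(B)$ using hyperbolic geometry. They had earlier considered abelian surfaces with quaternionic multiplication \cite{BT13}. Their theorems deal with one prime at a time and are stated without a rate of growth. This leaves the following problem.

\begin{prob}[Open image for pairs]
How large can the index of the joint adelic image be, in terms of the genus or the gonality of $B$?
\end{prob}

We treat elliptic curves and quaternionic surfaces together. Let $\Ocal$ be a maximal order in an indefinite quaternion algebra over $\Q$ of discriminant $D\geq1$. An \emph{$\Ocal$-surface} is an abelian surface $A/F$ with an embedding $\Ocal\to\End_F(A)$. Its Tate module is free of rank one over $\Oh=\Ocal\otimes\Zh$, and $\Gal(\overline F/F)$ acts on it through the group $\Oh^1$ of elements of reduced norm one. When $D=1$, we have $A=E\times E$ and $\Oh^1=\SL_2(\Zh)$, and we recover the representation attached to $E$.

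For $i=1,2$, let $A_i$ be an $\Ocal_i$-surface, with discriminant $D_i$. We call the pair $(A_1,A_2)$ \emph{generic} if neither surface is isotrivial and the two are not isogenous over $\overline F$. Let $I$ be the index of the joint image of Galois in $\Oh_1^1\times\Oh_2^1$, and let $I_n$ be the corresponding index modulo $n$. Our first result solves the problem for the genus, up to a logarithmic factor. Here $\varphi$ is Euler's function, and all implied constants in this introduction are absolute.

\begin{ithm}[cf.\ Theorem \ref{thm:main}\,$(a)$]\label{ithm:genus}
For every generic pair,
\[
\varphi(D_1)\varphi(D_2)\,I\ll(g+1)\log^2(g+2).
\]
Moreover, $\varphi(D_1)\varphi(D_2)\,I_n\ll\ell^2(g+1)$ for every $n\geq1$ and every prime $\ell\nmid nD_1D_2$.
\end{ithm}

Conversely, every open subgroup of index $I'$ contains the image of a generic pair with $g\ll\varphi(D_1)\varphi(D_2)I'$ (Proposition \ref{prop:examples}).

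Our second result concerns the gonality. Let $h(A)$ be the area of $B$ for the hyperbolic metric pulled back by the period map of $A$, divided by $2\pi$. For $A=E\times E$ this is $\frac16\deg j(E)$. We also need a condition, \emph{minimality at level $n$} (Definition \ref{def:minimal}), which excludes pairs obtained by an unnecessary base change. For elliptic curves it holds at every level as soon as $F=\C(j(E_1),j(E_2))$.

\begin{ithm}[cf.\ Theorem \ref{thm:main}\,$(b)$]\label{ithm:gon}
Let $(A_1,A_2)$ be a generic pair which is minimal at level $n$, and assume that $g>3(h(A_1)+h(A_2))$. Then
\[
\varphi(D_1)\varphi(D_2)\,I\ll\gon(B)\log^2(\gon(B)+1).
\]
Moreover, $\varphi(D_1)\varphi(D_2)\,I_n\ll\ell^2\gon(B)$ for every prime $\ell\nmid nD_1D_2$.
\end{ithm}

The exponent of $\gon(B)$ is again optimal. The two theorems have the following consequence for congruences.

\begin{icor}\label{icor:FM}
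Let $(A_1,A_2)$ be a generic pair, let $n$ be prime to $D_1D_2$, and let $\ell\nmid nD_1D_2$ be a prime. Suppose that there is a Galois-equivariant homomorphism $A_1[n]\to A_2[n]$ of exact order $n$, for instance an isomorphism. Then
\[
\varphi(D_1)\varphi(D_2)\,n^3\ll\ell^2(g+1).
\]
Under the hypotheses of Theorem \ref{ithm:gon}, one can replace $g+1$ by $\gon(B)$.
\end{icor}

\begin{rem}
For elliptic curves whose $j$-invariants generate $F$ and have degrees $\delta_1,\delta_2$, the genus can be as large as $(\delta_1-1)(\delta_2-1)$, while Theorem \ref{ithm:gon} asks for $g>(\delta_1+\delta_2)/2$. We do not know how to remove this hypothesis. Thus the gonality half of the problem is solved only in this range, and Theorem \ref{ithm:gon} does not contain the theorem of \cite{BT16}.
\end{rem}

Both proofs rest on a lower bound for the degree of a correspondence between two modular or Shimura curves. The idea of turning a relation on the Jacobian into an equality of divisors by means of the gonality was used for automorphisms by Kenku and Momose \cite{KM} and by Dose, Lido and Mercuri \cite{DLM}. It is also used for points of low degree, see \cite{DS}. The relation we use is a resultant of two Eichler--Shimura polynomials. It holds for every homomorphism of Jacobians, whatever its field of definition, so the CM factors need no separate treatment. To exploit it we adapt a Lie group argument of Edixhoven \cite{Edi}, which Yafaev \cite{Yaf} extended to Shimura curves.

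As in \cite{BT16}, the genus is then estimated by the Riemann--Hurwitz formula, but we control the ramification by adjunction. For the gonality we use the theorem of Beltrametti and Sommese \cite{BS}, in the spirit of Lazarsfeld's bounds for curves on surfaces \cite{Laz}.

Section \ref{sec:overview} reformulates the theorems in terms of curves on a product of two Shimura curves and fixes notation. Section \ref{sec:background} collects standard facts. The bound for correspondences is proved in Section \ref{sec:degree}. We prove the genus bound in Sections \ref{sec:large} and \ref{sec:small}, and the gonality bound in Section \ref{sec:gonality}. Section \ref{sec:examples} contains the proof of Corollary \ref{icor:FM} and the examples.

\section{Overview of the strategy}\label{sec:overview}

\subsection{Overview}

Fix an isomorphism $\Ocal\otimes\R\cong M_2(\R)$, so that the group $\Ocal^1$ acts on the upper half-plane $\Hcal$.

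\begin{defi}[Curves and volumes]
Let $N\subset\Oh^1$ be an open subgroup containing $-1$. We put $\Gamma_N=N\cap\Ocal^1$ and denote by $X_N$ the smooth compactification of $\Gamma_N\backslash\Hcal$. Its \emph{volume} $v(X_N)$ is the hyperbolic area of $\Gamma_N\backslash\Hcal$ divided by $2\pi$.
\end{defi}

By strong approximation and the area formula \cite[Chapters 28 and 39]{Voi},
\begin{equation}\label{eq:volume}
v(X_N)=\tfrac16\,\varphi(D)\,[\Oh^1:N].
\end{equation}

\begin{defi}[Good primes]
A prime $\ell$ is \emph{good} for $N$ if $\ell\nmid D$ and $N$ contains the factor $\Ocal_\ell^1\cong\SL_2(\Z_\ell)$ of $\Oh^1$.
\end{defi}

\begin{defi}[Dense monodromy]
Let $C$ be an irreducible projective curve with non-constant maps $f_i\colon C\to X_{N_i}$ for $i=1,2$. Remove from its normalization the preimages of the cusps and elliptic points. The fundamental group of the remaining curve maps to $\Gamma_{N_1}/\{\pm1\}\times\Gamma_{N_2}/\{\pm1\}$. We say that $C$ has \emph{dense monodromy} if the image is Zariski dense in $\PSL_2(\R)^2$.
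\end{defi}

The following bound is proved in Section \ref{sec:degree}.

\begin{prop}\label{prop:degree}
Suppose that $C$ has dense monodromy, and let $\ell$ be good for $N_1$ and $N_2$. Then
\[
\deg f_1\geq\frac{v(X_{N_2})}{250\,\ell^2}\qquad\text{and}\qquad\deg f_2\geq\frac{v(X_{N_1})}{250\,\ell^2}.
\]
\end{prop}

Now let $(A_1,A_2)$ be a generic pair and let $n\geq1$. Let $H\subset\Oh_1^1\times\Oh_2^1$ be the open subgroup generated by the joint image, by $\{\pm1\}^2$, and by the elements congruent to $1$ modulo $n$. Let $H_i$ be the projection of $H$ to the $i$-th factor, and let $N_i$ be its intersection with that factor. By Goursat's lemma,
\[
G:=H/(N_1\times N_2)\cong H_1/N_1\cong H_2/N_2 .
\]
Put $X_i=X_{N_i}$ and $Y_i=X_{H_i}$. The finite group $G$ acts faithfully on $X_i$ with quotient $Y_i$. The quantity that we will bound is
\begin{equation}\label{eq:V}
V:=\frac{v(X_1)v(X_2)}{|G|}=v(Y_1)v(X_2)=v(X_1)v(Y_2).
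\end{equation}
The index of $H$ is at least $I_n/4$, so \eqref{eq:volume} gives
\begin{equation}\label{eq:VI}
V\geq\tfrac1{144}\,\varphi(D_1)\varphi(D_2)\,I_n .
\end{equation}

The map $\Gal(\overline F/F)\to G$ is surjective, and defines a connected Galois cover $C\to B$ with group $G$. The period maps (\S\ref{subsec:monodromy}) give a $G$-equivariant morphism
\[
f=(f_1,f_2)\colon C\longrightarrow X_1\times X_2 ,
\]
and $C$ has dense monodromy by Lemma \ref{lem:dense}. We put $d_i=\deg f_i$. This is also the degree of the induced map $B\to Y_i$, so that
\begin{equation}\label{eq:height}
h(A_i)=d_i\,v(Y_i)=d_i\,v(X_i)/|G| .
\end{equation}

\begin{defi}[Minimal pairs]\label{def:minimal}
The pair is \emph{minimal at level $n$} if the map $B\to(X_1\times X_2)/G$ is birational onto its image.
\end{defi}

Since $G$ acts faithfully on $f(C)$, it is equivalent to ask that $f$ be birational onto its image. A pair which is minimal at level $n$ is minimal at every multiple of $n$.

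\begin{thm}\label{thm:main}
With this notation, let $\ell$ be the least prime which is good for $N_1$ and $N_2$.

$(a)$ We have $V\ll\ell^2(g+1)$, with an absolute implied constant.

$(b)$ If the pair is minimal at level $n$ and $g>3(h(A_1)+h(A_2))$, then $V\leq1000\,\ell^2\gon(B)$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{ithm:genus} and \ref{ithm:gon}]
Every prime not dividing $nD_1D_2$ is good for $N_1$ and $N_2$. So the bounds for $I_n$ follow from Theorem \ref{thm:main} and \eqref{eq:VI}.

Since $v(Y_i)\geq1/6$, we have $v(X_i)\leq6V$. Lemma \ref{lem:goodprime} then gives
\begin{equation}\label{eq:ell}
\ell\ll\log(V+2).
\end{equation}
Part $(a)$ yields $V\ll(g+1)\log^2(V+2)$, hence $V\ll(g+1)\log^2(g+2)$. This bound does not depend on $n$. The joint image is closed, so $I$ is the supremum of the $I_n$, and Theorem \ref{ithm:genus} follows. For Theorem \ref{ithm:gon} we argue in the same way with part $(b)$, at all multiples of the given level.
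\end{proof}

Part $(a)$ follows at once from Proposition \ref{prop:degree} if $Y_1$ or $Y_2$ has large volume. This leaves finitely many possibilities for $(Y_1,Y_2)$, but $G$ is still unbounded, and we have to show that $C\to B$ has little ramification. For part $(b)$, we show that the general fibre of a pencil of small degree on $C$ would impose independent conditions on an adjoint linear system of $X_1\times X_2$. This bounds the genus of $C$ from above.

\subsection{Notation}

\begin{itemize}
\item $\Ocal_p=\Ocal\otimes\Z_p$, and a superscript $1$ denotes the elements of reduced norm one.
\item $K(n)$ is the kernel of $\Oh^\times\to(\Ocal/n\Ocal)^\times$.
\item $g(X)$ is the genus of a smooth projective curve $X$.
\item If $G$ acts on $X$, then $G_x$ is the stabilizer of $x$. For a subgroup $P\subset G$, its fixed locus is $X^P$ and its normalizer is $N_G(P)$.
\item A \emph{very general} point of a complex curve is a point outside a suitable countable set.
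\item $\tau(m)$ is the number of divisors of $m$.
\end{itemize}

\section{Background material on modular and Shimura curves}\label{sec:background}

\subsection{Gonality and genus}

\begin{prop}[\cite{Zog,Abr}]\label{prop:abr}
For $X=X_N$ we have
\[
\tfrac3{64}\,v(X)\leq\gon(X)\leq g(X)+1\qquad\text{and}\qquad2g(X)-2\leq v(X).
\]
\end{prop}

The first inequality combines the bound $\lambda_1\cdot\mathrm{area}\leq8\pi\gon(X)$ with Selberg's bound $\lambda_1\geq3/16$, which holds for $D>1$ by the Jacquet--Langlands correspondence. The other two follow from the Riemann--Roch and Gauss--Bonnet theorems. We will also use the fact that a curve which dominates $X$ has gonality at least $\gon(X)$.

\subsection{Good primes and Hecke correspondences}\label{subsec:hecke}

\begin{lem}\label{lem:goodprime}
The least prime which is good for $N_1$ and $N_2$ is $O(\log(2+v(X_{N_1})v(X_{N_2})))$.
\end{lem}

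\begin{proof}
We follow \cite[IV.3.4]{Ser68}. Let $N\subset\Oh^1$ be open, and let $p\geq7$ be a prime not dividing $D$ which is not good for $N$. Suppose that $N$ projects onto $\SL_2(\Z_p)$. Then $N\cap\SL_2(\Z_p)$ is a proper normal subgroup of $\SL_2(\Z_p)$. The quotient surjects onto $\PSL_2(\F_p)$, and by Goursat's lemma it is a subquotient of $\prod_{q\neq p}\Ocal_q^1$. This is impossible, because the only possible non-abelian simple subquotients of $\Ocal_q^1$ are $\PSL_2(\F_q)$ and $\PSL_2(\F_5)$.

So the projection of $N$ is a proper closed subgroup of $\SL_2(\Z_p)$. Its image in the simple group $\PSL_2(\F_p)$ is then proper, and therefore has index at least $p$. It follows that the product of all the primes which are not good for $N$ is at most $30D[\Oh^1:N]\ll v(X_N)^2$. We conclude by Chebyshev's estimate.
\end{proof}

Let $\ell$ be good for $N$. Choose $m$ prime to $\ell$ with $K(m)\cap\Oh^1\subset N$. Let $M$ be the canonical model over $\Q$ of the compactified Shimura curve of level $N\cdot K(m)$. Its geometric components are curves $X_{uNu^{-1}}$ with $u\in\Oh^\times$. They all have the same volume, and $X_N$ is one of them. Let $J=\operatorname{Pic}^0(M)$. This is an abelian variety over $\Q$, which over $\Qb$ is the product of the Jacobians of the components.

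The curve $M$ carries the Hecke correspondence $T$ at $\ell$, of degree $\ell+1$, and the diamond automorphism $S$ at $\ell$, of finite order. They commute and are defined over $\Q$.

\begin{prop}[Eichler--Shimura relation, \cite{Shi67,Shi71,Mor}]\label{prop:ES}
The abelian variety $J$ has good reduction at $\ell$. After replacing $T$ and $S$ by their transposes if necessary, the Frobenius endomorphism of the reduction satisfies
\[
\Fr^2-T\Fr+\ell S=0 .
\]
\end{prop}

\subsection{Monodromy}\label{subsec:monodromy}

We refer to \cite[Chapter 43]{Voi} for the moduli interpretation. An $\Ocal$-surface $A/F$ extends to an abelian scheme over a dense open subset $B^\circ\subset B$. The first homology group of a fibre is free of rank one over $\Ocal$. A suitable choice of generator gives a homomorphism $\pi_1(B^\circ)\to\Ocal^1$ and an equivariant holomorphic period map from the universal cover of $B^\circ$ to $\Hcal$. The Galois image is the closure in $\Oh^1$ of the image of $\pi_1(B^\circ)$.

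If $A$ is not isotrivial, then $B$ dominates $X_{\Oh^1}$. The image of $\pi_1(B^\circ)$ then has finite index in $\Ocal^1$, and is Zariski dense in $\SL_2$.

\begin{lem}\label{lem:dense}
Let $A_1,A_2$ be non-isotrivial. If the image of $\pi_1(B^\circ)$ is not Zariski dense in $\SL_2\times\SL_2$, then $A_1$ and $A_2$ are isogenous over $\overline F$.
\end{lem}

\begin{proof}
Write the local system $H_1(A_i,\C)$ as $\mathbb V_i\otimes W_i$, where $W_i$ is the simple $\Ocal_i\otimes\C$-module. The Hodge decomposition comes from a decomposition of $\mathbb V_i$ into two lines, of types $(-1,0)$ and $(0,-1)$.

By Goursat's lemma, the identity component of the Zariski closure is the graph of an automorphism of $\SL_2$. So after a finite base change $\mathbb V_1\cong\mathbb V_2$, and the space of flat homomorphisms $\mathbb V_1\to\mathbb V_2$ is a line. By the theorem of the fixed part \cite[4.1.2]{Del}, this line has pure Hodge type. It is spanned by an isomorphism, so the type is $(0,0)$. Hence there is a non-zero flat map $H_1(A_1,\Q)\to H_1(A_2,\Q)$ of type $(0,0)$. A multiple of it comes from a homomorphism $A_1\to A_2$ \cite[4.4.3]{Del}. Each $A_i$ is isogenous to a power of a simple abelian variety, so $A_1$ and $A_2$ are isogenous.
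\end{proof}

\section{A lower bound for the degree of a correspondence}\label{sec:degree}

In this section we prove Proposition \ref{prop:degree}. Let $M_i$ and $J_i$ be attached to $N_i$ and $\ell$ as in \S\ref{subsec:hecke}. An irreducible curve in $M_1\times M_2$ is called \emph{transverse} if neither projection is constant on it.

\subsection{Hecke orbits}

The \emph{Hecke orbit} of a non-cuspidal point of $M_1\times M_2$, represented by $(z_1,z_2)\in\Hcal^2$, is the set of images of the points $(q_1z_1,q_2z_2)$ in all the components. Here $q_i$ runs through the elements of $\Ocal_i\otimes\Q$ of positive norm.

\begin{lem}\label{lem:orbit}
Let $C$ and $C'$ be transverse curves, and assume that $C$ has dense monodromy. Then the Hecke orbit of a very general point of $C$ meets $C'$ in a finite set.
\end{lem}

\begin{proof}
Let $\Ccal\subset\Hcal^2$ be an irreducible analytic component of the preimage of $C$. Its stabilizer $\Stab(\Ccal)$ in $\PSL_2(\R)^2$ is closed, and contains the monodromy group of $C$ for a suitable base point. By density, its Lie algebra is an ideal of $\mathfrak{sl}_2(\R)^2$. If this ideal were non-zero, $\Ccal$ would contain a fibre of one of the projections $\Hcal^2\to\Hcal$, and $C$ would not be transverse. So $\Stab(\Ccal)$ is discrete.

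Let $\Gamma'\subset\PSL_2(\R)^2$ be the lattice which uniformizes the component containing $C'$. There are countably many pairs $q=(q_1,q_2)$, and countably many components $\Ccal'$ of the preimage of $C'$. For each choice, either $q\Ccal=\Ccal'$ or $\Ccal\cap q^{-1}\Ccal'$ is countable. So for very general $z\in\Ccal$, the point $qz$ lies above $C'$ only if $q\Ccal$ is a component of the preimage of $C'$.

It remains to see that such $q$ lie in finitely many cosets $\Gamma'q$. We may assume that one exists. The group $\Gamma'$ permutes the components $\Ccal'$ transitively, so it is enough to show that $\Gamma'\cap\Stab(\Ccal')$ has finite index in $\Stab(\Ccal')$. The latter group is conjugate to $\Stab(\Ccal)$, hence discrete. It acts faithfully and properly discontinuously on $\Ccal'$, preserving the area form of the product metric. The quotient of $\Ccal'$ by $\Gamma'\cap\Stab(\Ccal')$ has the same area as $C'$, which is finite. The index is the ratio of the areas of the two quotients, so it is finite.
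\end{proof}

\subsection{A relation on the Jacobians}

Let $\Zcal$ be the free abelian group on the transverse curves defined over $\Qb$. An element $Z\in\Zcal$ sends a point $x\in M_1$ to a divisor $Z(x)$ on $M_2$. It induces a homomorphism $J_1\to J_2$ over $\Qb$.

Fix a place of $\Qb$ above $\ell$, and an element $\sigma$ of its decomposition group which lifts $x\mapsto x^\ell$. Then $\sigma$ acts on $\Zcal$ by conjugation. We define four more operators on $\Zcal$ by
\[
T_1Z=Z\circ T,\qquad S_1Z=Z\circ S,\qquad T_2Z=T\circ Z,\qquad S_2Z=S\circ Z .
\]
These five operators commute. Put
\begin{equation}\label{eq:Phi}
\Phi=\sigma^2S_1T_2^2+\sigma^2S_2T_1^2-\sigma(S_2+\sigma^2S_1)T_1T_2+\ell\,(S_2-\sigma^2S_1)^2 .
\end{equation}

\begin{lem}\label{lem:relation}
For every $Z\in\Zcal$, the cycle $\Phi Z$ induces the zero homomorphism $J_1\to J_2$.
\end{lem}

\begin{proof}
The same five operators act on $\Hom_{\Qb}(J_1,J_2)$, compatibly with their action on $\Zcal$. Reduction at the chosen place embeds this group in $\Hom_{\overline\F_\ell}(\overline J_1,\overline J_2)\otimes\Q$. On the latter space define $\alpha(u)=u\circ\Fr$ and $\beta(u)=\Fr\circ u$. These operators are invertible, and they commute with each other and with the $T_i$ and $S_i$.

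If $u^{(\ell)}$ denotes the conjugate of $u$ by $x\mapsto x^\ell$, then $u^{(\ell)}\circ\Fr=\Fr\circ u$. So $\sigma$ acts as $\beta\alpha^{-1}$. By Proposition \ref{prop:ES}, the operator $\alpha$ is a common root of the polynomials
\[
t^2-T_1t+\ell S_1\qquad\text{and}\qquad\sigma^2t^2-\sigma T_2t+\ell S_2
\]
in a commutative ring. Their resultant therefore vanishes. This resultant is
\[
\ell^2(S_2-\sigma^2S_1)^2-\ell\,(\sigma^2T_1-\sigma T_2)(\sigma S_1T_2-S_2T_1)=\ell\,\Phi .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:nonzero}
If $C\in\Zcal$ is a transverse curve with dense monodromy, then $\Phi C\neq0$.
\end{lem}

\begin{proof}
Suppose that $\Phi C=0$, and put $R=\Z[T_1,\sigma^{\pm1},S_1^{\pm1},S_2^{\pm1}]$. As a polynomial in $T_2$ over $R$, the operator $\Phi$ has degree $2$ and invertible leading coefficient. Hence $T_2^kC\in RC+RT_2C$ for all $k\geq0$.

The orbit $\Sigma$ of $C$ under the group generated by $\sigma,S_1,S_2$ is finite, since $C$ is defined over a number field. So every component of $T^k\circ C$ is a component of $T^i\circ C'\circ T^j$ for some $C'\in\Sigma$, $i\in\{0,1\}$ and $j\geq0$.

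Let $(x,y)$ be a very general complex point of $C$. The union of the supports of the divisors $T^k(y)$ is infinite, because $y$ is not a CM point. For each $y''$ in this union, $(x,y'')$ lies on some $T^k\circ C$. So there are $C'\in\Sigma$ and $(x',y')\in C'$ such that $x'$ occurs in $T^j(x)$ and $y''$ occurs in $T^i(y')$, with $i\leq1$. Each $y'$ accounts for at most $\ell+2$ points $y''$. Thus the Hecke orbit of $(x,y)$ has infinitely many points on the curves of $\Sigma$. This contradicts Lemma \ref{lem:orbit}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:degree}}

By symmetry it is enough to bound $d=\deg f_1$. We first reduce to curves over $\Qb$. Normalize $C$ and spread out $(C,f_1,f_2)$ to a family over an irreducible variety over $\Qb$. After shrinking this variety, the curves punctured at the preimages of the cusps and elliptic points form a locally trivial topological fibration. A fibre above a $\Qb$-point then has the same degrees and the same monodromy group. Next, replacing $C$ by its image can only lower $d$ and enlarge the monodromy group. So we may assume that $C\in\Zcal$ is a transverse curve.

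Write $Z=\Phi C=Z^+-Z^-$, where $Z^+$ and $Z^-$ are effective with no common component. By \eqref{eq:Phi}, for every $x\in M_1$,
\[
\deg Z^+(x)+\deg Z^-(x)\leq\big(4(\ell+1)^2+4\ell\big)d\leq11\,\ell^2d .
\]
We have $Z\neq0$ by Lemma \ref{lem:nonzero}. As the components of $Z$ are transverse, there are two points $x,x'$ on one component of $M_1$ with $Z(x)\neq Z(x')$. By Lemma \ref{lem:relation}, the divisor $Z(x)-Z(x')$ is principal on each component of $M_2$. Some component therefore carries a non-constant function of degree at most
\[
\deg Z^-(x)+\deg Z^+(x')=\deg Z^-(x)+\deg Z^+(x)\leq11\,\ell^2d .
\]
Proposition \ref{prop:abr} gives $11\,\ell^2d\geq\frac3{64}v(X_{N_2})$, and the result follows. \qed

\section{The genus bound when one quotient has large volume}\label{sec:large}

From now on we use the notation of Theorem \ref{thm:main}.

\begin{prop}\label{prop:large}
If $v(Y_1)\geq128$ or $v(Y_2)\geq128$, then $V\leq8000\,\ell^2(g-1)$.
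\end{prop}

\begin{proof}
Say $v(Y_1)\geq128$. Proposition \ref{prop:abr} gives $g(Y_1)-1\geq\frac3{64}v(Y_1)-2\geq\frac1{32}v(Y_1)$. By the Riemann--Hurwitz formula for $B\to Y_1$, Proposition \ref{prop:degree} and \eqref{eq:V},
\[
g-1\geq d_1\big(g(Y_1)-1\big)\geq\frac{v(X_2)}{250\,\ell^2}\cdot\frac{v(Y_1)}{32}=\frac{V}{8000\,\ell^2}.\qedhere
\]
\end{proof}

\begin{rem}
Without any hypothesis on the $Y_i$, Proposition \ref{prop:degree} and \eqref{eq:height} give $V\leq250\,\ell^2h(A_i)$ for $i=1,2$. So the index is also almost linearly bounded by the smaller of the two heights.
\end{rem}

\section{Dealing with quotients of small volume}\label{sec:small}

We now assume that $v(Y_1)$ and $v(Y_2)$ are less than $128$. By \eqref{eq:volume}, the discriminants $D_i$ and the indices of the $H_i$ are bounded. The maximal orders of a given discriminant are conjugate, and $\Oh_i^1$ is topologically finitely generated. So there are only finitely many possibilities for $(\Ocal_i,H_i)$, and constants which depend only on these data are absolute.

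\subsection{Normal subgroups}

The following lemma is a form of the well-known description of normal congruence subgroups.

\begin{lem}\label{lem:normal}
Let $U\subset\Oh^1$ be an open subgroup, and let $N$ be an open normal subgroup of $U$. Let $m$ be the largest integer such that $N\subset\Zh+m\Oh$. Then $[U:N]\ll_Um^3$.
\end{lem}

\begin{proof}
For a prime $p$, put $r=v_p(m)$, $U_p=U\cap\Ocal_p^1$ and $N_p=N\cap\Ocal_p^1$. It is enough to show that $N_p$ contains all elements of $\Ocal_p^1$ congruent to $1$ modulo $p^{r+c_p}$, where $c_p$ depends only on $U$ and is zero for almost all $p$. Choose an element of $N$ whose $p$-component $\nu$ is not scalar modulo $p^{r+1}$. The group $N_p$ is open and normal in $U_p$, and it contains the commutator $[\nu,u]$ for every $u\in U_p$.

For almost all $p$ we have $p\geq5$ and $U_p=\SL_2(\Z_p)$. The open normal subgroups of this group are the principal congruence subgroups and their products with $\{\pm1\}$ \cite{Kli}. Suppose that $N_p$ does not contain the one of level $p^r$. Then $[\nu,u]\equiv\pm1$ modulo $p^{r+1}$ for all $u$. The sign is a character of the perfect group $\SL_2(\Z/p^{r+1}\Z)$, so it is trivial. Thus $\nu$ is scalar modulo $p^{r+1}$, a contradiction.

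Let $p$ be one of the remaining primes. In this paragraph, constants depend only on $U$ and $p$. Let $\mathfrak g\subset\Ocal_p$ be the lattice of elements of trace zero. Fix $e$ such that $\exp$ is an isometry from $p^e\mathfrak g$ onto an open subgroup of $U_p$. By the choice of $\nu$, there is $x\in p^e\mathfrak g$ such that $\nu x\nu^{-1}-x$ has valuation at most $r+O(1)$. Hence $[\nu,\exp x]=\exp y$, where $y$ has valuation $t\leq r+O(1)$.

The group $N_p$ contains $\exp(\lambda\,uyu^{-1})$ for all $\lambda\in\Z_p$ and $u\in U_p$. The action of $U_p$ on $\mathfrak g\otimes\Q_p$ is irreducible, and the set of primitive vectors of $\mathfrak g$ is compact. So the $\Z_p$-span of the conjugates $uyu^{-1}$ contains $p^{t+c}\mathfrak g$ for a constant $c$. Let $s\geq t+2c+3$. Every $z\in p^s\mathfrak g$ is a sum of terms $\lambda\,uyu^{-1}$ lying in $p^{s-c}\mathfrak g$. The product of their exponentials lies in $N_p$ and is congruent to $\exp z$ modulo $p^{s+1}$. By successive approximation, $N_p$ contains $\exp(p^s\mathfrak g)$.
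\end{proof}

\subsection{Counting fixed points}

\begin{prop}\label{prop:fixed}
Let $W=\sum|G_z|^2$, where $z$ runs through the points of $X_1\times X_2$ with $G_z\neq1$. Then $W\ll|G|^{7/4}$.
\end{prop}

\begin{proof}
Let $m$ be the largest integer with $N_1\subset\Zh+m\Oh_1$. By Lemma \ref{lem:normal}, $m\gg|G|^{1/3}$.

Stabilizers of points of $X_1$ and $X_2$ are cyclic. Let $P\neq1$ be a subgroup of $G$. If $P$ fixes two points $y$ and $ay$ of $X_2$, with $a\in G$, then $P$ and $a^{-1}Pa$ are subgroups of $G_y$ of the same order, so $a\in N_G(P)$. The cover $X_2\to Y_2$ is branched only over the cusps and elliptic points of $Y_2$, whose number is bounded. Hence $|X_2^P|\ll|N_G(P)|/|P|$, and
\begin{equation}\label{eq:W}
W\leq\sum_{x\in X_1}\ \sum_{1\neq P\subset G_x}|P|^2\,|X_2^P|\ll\sum_{x\in X_1}\ \sum_{1\neq P\subset G_x}|P|\,|N_G(P)| .
\end{equation}

The points $x$ with $G_x\neq1$ form a bounded number of orbits. Each orbit contains a point $x$ such that $G_x$ is generated by the image of an elliptic or parabolic element $\gamma$, taken from a fixed finite subset of $\Gamma_{H_1}$. Put $w=|G_x|$. A subgroup $P\neq1$ of $G_x$ is generated by $\gamma^k$ for a proper divisor $k$ of $w$. We claim that
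\begin{equation}\label{eq:normalizer}
|N_G(P)|\ll|G|\,k/m .
\end{equation}

Write $\Ocal_1\cap\Q[\gamma]=\Z\oplus\Z\xi$ and $\gamma^k=a+b\xi$. Then $0<|b|\ll k$. Suppose that the image of $u\in H_1$ normalizes $P$. Then $u\gamma^ku^{-1}$ is a power of $\gamma$ times an element of $N_1$, so it lies in $\Zh[\xi]+m\Oh_1$. As $\Ocal_1/\Z[\xi]$ is torsion-free, we get
\[
u\xi u^{-1}\in\Zh[\xi]+m'\Oh_1,\qquad\text{where } m'=m/\gcd(m,b)\gg m/k .
\]
So $u$ normalizes the image of $\Z[\xi]$ in $\Ocal_1/m'\Ocal_1$. Since $H_1$ has bounded index, \eqref{eq:normalizer} will follow if this subring has $\gg m'$ conjugates under $\Oh_1^1$.

The number of conjugates is a product over the prime powers $p^r$ exactly dividing $m'$. Suppose that $p\nmid D_1$. As $\xi$ is not scalar modulo $p$, in a suitable basis it is a matrix $\left(\begin{smallmatrix}0&*\\1&e\end{smallmatrix}\right)$. Its conjugate by $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ is $\left(\begin{smallmatrix}t&*\\1&e-t\end{smallmatrix}\right)$. The subring generated by this matrix determines $2t$ modulo $p^r$. This gives at least $p^r$ conjugates for $p$ odd, and at least $p^r/2$ for $p=2$. For $p\mid D_1$ there are only finitely many pairs $(p,\xi)$ to consider. The map $u\mapsto u\Q_p[\xi]u^{-1}$ from $\Ocal_{1,p}^1$ to the Grassmannian of planes is analytic with non-zero differential. So its image meets $\gg p^r$ residue classes modulo $p^r$. This proves \eqref{eq:normalizer}.

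The orbit of $x$ has $|G|/w$ points, so its contribution to \eqref{eq:W} is
\[
\ll\frac{|G|}{w}\sum_{k\mid w}\frac wk\cdot\frac{|G|\,k}{m}=\frac{\tau(w)\,|G|^2}{m}.
\]
Finally $\tau(w)\ll|G|^{1/12}$ and $m\gg|G|^{1/3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}\,\texorpdfstring{$(a)$}{(a)}}

By Proposition \ref{prop:large}, we may keep the assumption of this section. Then $V$, $v(X_1)$ and $v(X_2)$ are all comparable to $|G|$, and we may assume that $|G|$ is large. By Proposition \ref{prop:abr}, $g(X_1)$ and $g(X_2)$ are also comparable to $|G|$. By \eqref{eq:ell}, we have $\ell\ll\log|G|$.

Let $\overline C=f(C)$, let $C_0$ be its normalization, and put $B_0=C_0/G$. As $B$ dominates $B_0$, we have $g\geq g(B_0)$. Let $d$ be the larger of the degrees of $C_0$ over $X_1$ and $X_2$. The curve $C_0$ has dense monodromy, so
\begin{equation}\label{eq:d}
d\gg|G|/\ell^2
\end{equation}
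by Proposition \ref{prop:degree}. The Riemann--Hurwitz formula, applied to the maps $C_0\to X_i$ and $C_0\to B_0$, gives
\begin{equation}\label{eq:RH}
d\,|G|\ll2g(C_0)-2=|G|\big(2g(B_0)-2\big)+R,\qquad\text{where } R=\sum_{c\in C_0}(|G_c|-1).
\end{equation}

Let $\mu_z$ be the multiplicity of $\overline C$ at $z$, and let $\omega$ be the canonical class of $X_1\times X_2$. The Castelnuovo--Severi inequality gives $\overline C^2\leq2d^2$. By adjunction and \eqref{eq:d},
\[
\sum_z\mu_z(\mu_z-1)\leq\overline C^2+\omega\cdot\overline C+2\ll d^2+d\,|G|\ll\ell^2d^2 .
\]
There are at most $\mu_z$ points $c\in C_0$ above $z$, and each satisfies $G_c\subset G_z$. We sum over the points $z\in\overline C$ with $G_z\neq1$, and use the Cauchy--Schwarz inequality and Proposition \ref{prop:fixed}:
\[
R\leq\sum_z|G_z|+\sum_z(\mu_z-1)|G_z|\ll W+\ell d\sqrt W\ll|G|^{7/4}+\ell d\,|G|^{7/8}.
\]
By \eqref{eq:d} and the bound for $\ell$, this is $o(d\,|G|)$ as $|G|\to\infty$. For $|G|$ large, \eqref{eq:RH} therefore gives $g(B_0)\gg d\gg|G|/\ell^2\gg V/\ell^2$. \qed

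\section{The gonality bound}\label{sec:gonality}

We use the following extension of Reider's theorem.

\begin{thm}[Beltrametti--Sommese, {\cite[Theorem 2.1]{BS}}]\label{thm:BS}
Let $L$ be an ample divisor on a smooth projective complex surface with canonical class $\omega$. Let $\Xi$ be a set of $r$ points, with $L^2\geq4r+1$. Suppose that $\Xi$ fails to impose independent conditions on the sections of $\omega+L$, and that it is minimal with this property. Then there is an effective divisor $\Delta$ containing $\Xi$ such that
\[
L\cdot\Delta-r\leq\Delta^2<\tfrac12L\cdot\Delta<r .
\]
\end{thm}

We return to the notation of Theorem \ref{thm:main}, with no assumption on the $Y_i$. Put $v_i=v(X_i)$. Choose a divisor of degree $\lceil v_i\rceil$ on $X_i$, and let $L$ be the sum of the pullbacks of these two divisors to $X_1\times X_2$. It is ample, and $L^2\geq2v_1v_2$.

\begin{prop}\label{prop:independent}
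Assume that $f$ is birational onto its image. Let $\pi\colon C\to\P^1$ be a non-constant map of degree $k<v_1v_2/(1000\,\ell^2)$. For very general $s\in\P^1$, the set $\Xi_s=f(\pi^{-1}(s))$ consists of $k$ points, which impose independent conditions on the sections of $\omega+L$.
\end{prop}

\begin{proof}
The first assertion is clear. We begin with two observations on curves through the points of $\Xi_s$.

First, let $\Delta_0$ be a transverse curve which meets $\Xi_s$. The fibres of $A_1$ and $A_2$ are isogenous at only countably many points of $B$. So each point of $\Xi_s$ is non-cuspidal and represents two non-isogenous surfaces. A finite cover of $\Delta_0$ carries the two families that $\Delta_0$ parametrizes, and these cannot be geometrically isogenous. By Lemma \ref{lem:dense}, $\Delta_0$ has dense monodromy. Proposition \ref{prop:degree} then gives
\begin{equation}\label{eq:transverse}
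L\cdot\Delta_0\geq\frac{v_1v_2}{250\,\ell^2}>2k .
\end{equation}

Second, let $\Delta_0=\{x\}\times X_2$ be a fibre. Let $C'$ be the normalization of the image of $(f_1,\pi)\colon C\to X_1\times\P^1$, and let $e$ be the degree of $C\to C'$. For general $s$, the fibre $\Delta_0$ contains either $0$ or $e$ points of $\Xi_s$. The curve $C'$ dominates $X_1$ and has a map of degree $k/e$ to $\P^1$. So $k/e\geq\gon(X_1)\geq\frac3{64}v_1$, and $e\leq v_2/4$. Hence
\begin{equation}\label{eq:fibre}
|\Xi_s\cap\Delta_0|\leq\tfrac14\,L\cdot\Delta_0 .
\end{equation}
The same holds for the fibres of the other projection.

Suppose now that $\Xi_s$ fails to impose independent conditions. Choose a minimal subset $\Xi$ with this property, and let $r\leq k$ be its cardinality. We have $L^2\geq4k+1$, so Theorem \ref{thm:BS} gives an effective divisor $\Delta$ containing $\Xi$ with $L\cdot\Delta<2r$. By \eqref{eq:transverse}, every component of $\Delta$ which meets $\Xi$ is a fibre. Summing \eqref{eq:fibre} over these components gives $r\leq\frac14L\cdot\Delta<r/2$, which is absurd.
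\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,$(b)$]
Suppose that $\gon(B)<V/(1000\,\ell^2)$. Composing $C\to B$ with a map $B\to\P^1$ of least degree gives a map $\pi\colon C\to\P^1$ of degree
\[
k=|G|\gon(B)<\frac{v_1v_2}{1000\,\ell^2}.
\]
Let $\mathcal L$ be the pullback to $C$ of the line bundle attached to $\omega+L$. By Proposition \ref{prop:independent}, the global sections of the rank $k$ vector bundle $\pi_*\mathcal L$ generate its fibre at a very general point. So $\pi_*\mathcal L$ is a sum of line bundles of non-negative degree on $\P^1$, and $\chi(\mathcal L)\geq k$. By the Riemann--Roch and Riemann--Hurwitz formulas,
\[
\deg\mathcal L\geq g(C)-1+k\geq|G|\,(g-1)+|G|=|G|\,g .
\]

On the other hand, $2g(X_i)-2+\lceil v_i\rceil\leq3v_i$. For $v_i\geq1/2$ this follows from Proposition \ref{prop:abr}. For $v_i<1/2$, the curve $X_i$ has genus zero by the Gauss--Bonnet theorem, and the left side is negative. Using \eqref{eq:height}, we get
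\[
\deg\mathcal L\leq3(d_1v_1+d_2v_2)=3\,|G|\,\big(h(A_1)+h(A_2)\big).
\]
Thus $g\leq3(h(A_1)+h(A_2))$, contrary to the hypothesis.
\end{proof}

\section{Congruences and examples}\label{sec:examples}

\subsection{Congruences}

\begin{proof}[Proof of Corollary \ref{icor:FM}]
As $n$ is prime to $D_i$, we have $\Ocal_i/n\Ocal_i\cong M_2(\Z/n\Z)$. The Galois module $A_i[n]$ is the sum of two copies of the standard representation of $\SL_2(\Z/n\Z)$. A homomorphism $A_1[n]\to A_2[n]$ thus consists of four $2\times2$ blocks. If it has exact order $n$, then for each prime $p\mid n$ one of the blocks is non-zero modulo $p$. By the Chinese remainder theorem, the joint image fixes a matrix $u\in M_2(\Z/n\Z)$ which is non-zero modulo every prime factor of $n$. Here the action is $(\gamma_1,\gamma_2)\cdot u=\gamma_2u\gamma_1^{-1}$.

By row and column operations, the orbit of $u$ under $\SL_2(\Z/n\Z)^2$ contains every matrix with the same determinant whose first row has order $n$. There are $n^3\prod_{p\mid n}(1-p^{-2})$ such matrices. So $I_n\geq n^3/\zeta(2)$, and we apply Theorems \ref{ithm:genus} and \ref{ithm:gon}.
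\end{proof}

\begin{rem}
For a generic pair of elliptic curves, the $n$-torsion of the Brauer group of $(E_1\times E_2)_{\overline F}$ is the Galois module $\Hom(E_1[n],E_2[n])$ \cite{SZ}. The inequality $I\geq n^3/\zeta(2)$ and Theorem \ref{ithm:genus} therefore show that the Galois-invariant part of this Brauer group has exponent $O((g+1)^{1/3}\log^{2/3}(g+2))$.
\end{rem}

\subsection{Optimality}

\begin{prop}\label{prop:examples}
Let $H'\subset\Oh_1^1\times\Oh_2^1$ be an open subgroup of index $I'$.

$(a)$ There is a generic pair whose joint image lies in $H'$, over a curve of genus $O(\varphi(D_1)\varphi(D_2)I')$.

$(b)$ Suppose that $D_1=D_2=1$ and that $H'$ contains $\{\pm1\}^2$. Then there is a pair satisfying the hypotheses of Theorem \ref{ithm:gon} at some level, whose joint image lies in $H'$, over a curve of gonality at most $10\,I'$.
\end{prop}

\begin{proof}
$(a)$ The group $\Ocal_i^1\cap K(3)$ is torsion-free and has bounded index in $\Ocal_i^1$. The corresponding compactified curve $X_i'$ has at most four cusps, and away from them it carries a non-isotrivial family of $\Ocal_i$-surfaces. Its genus is $O(\varphi(D_i))$, so it has a map $u_i\colon X_i'\to\P^1$ of degree $O(\varphi(D_i))$.

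Compose $u_2$ with a very general automorphism of $\P^1$, and let $B_1$ be a component of $X_1'\times_{\P^1}X_2'$. The two families form a generic pair over $B_1$, because an isogeny class is countable. By the Riemann--Hurwitz formula, the non-cuspidal part $B_1^\circ$ has Euler characteristic $O(\varphi(D_1)\varphi(D_2))$. The preimage of $H'$ in $\pi_1(B_1^\circ)$ defines an unramified cover of degree at most $I'$, and we take for $B$ its compactification.

$(b)$ Put $\Gamma=H'\cap\SL_2(\Z)^2$. The two $j$-invariants define a finite map $\Gamma\backslash\Hcal^2\to\mathbb A^1\times\mathbb A^1$ of degree $I'$. Let $B_1\subset\P^1\times\P^1$ be a very general curve of bidegree $(10,10)$, which is smooth of genus $81$. Let $B$ be the smooth projective model of a component of its preimage, and let $\delta\leq I'$ be the degree of $B\to B_1$.

Take elliptic curves $E_1,E_2$ over $\C(B)$ whose $j$-invariants are the two coordinates. They form a generic pair. Since $H'$ contains $\{\pm1\}^2$, their joint image lies in $H'$ for a suitable choice of bases. The curve $B$ is birational onto its image in $\Gamma\backslash\Hcal^2$, so the pair is minimal at the level of $H'$. Finally,
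\[
g\geq80\,\delta+1>10\,\delta=3\big(h(E_1^2)+h(E_2^2)\big)\qquad\text{and}\qquad\gon(B)\leq10\,\delta .\qedhere
\]
\end{proof}

\end{document}
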